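\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\def\R{\mathbb R}
\def\Sp{\mathbb S}
\def\N{\mathcal N}
\def\e{\varepsilon}
\def\Vol{\operatorname{Vol}}
\def\id{\operatorname{id}}
\def\Ric{\operatorname{Ric}}
\def\Rm{\operatorname{Rm}}

\numberwithin{equation}{section}

\begin{document}
\title[Ancient solutions of large density]{\bf Ancient Solutions with Nonnegative Isotropic Curvature and Large Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We show that in every dimension $n\geq 4$, a nonflat ancient Ricci flow with nonnegative isotropic curvature, whose asymptotic Gaussian density exceeds that of $\Sp^{n-2}\times\R^2$, is the round sphere, the round cylinder, the Bryant soliton or Perelman's oval. The flow is assumed complete, with bounded curvature on compact time intervals. The threshold is sharp, and the isotropic curvature may even be slightly negative relative to the scalar curvature. In particular, for flows asymptotic to a round neck, this removes the uniform positivity assumed in the work of Brendle--Naff, Cho--Li and Brendle--Tsiamis.
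\end{abstract}

\section{Introduction}
An ancient solution is a Ricci flow $(M^n,g(t))$ defined for $t\in(-\infty,0]$. Throughout, $n\geq4$, and Ricci flows are connected, complete and of bounded curvature on compact time intervals. Ancient solutions model the singularities of the flow, and the self-similar ones among them come from gradient shrinking solitons,
\begin{equation}\label{eq:soliton}
  \Ric+\nabla\nabla f=\frac12 g.
\end{equation}
We study them under a lower bound for the isotropic curvature of Micallef and Moore \cite{MM88}, that is, for the function
\begin{equation*}
  \psi=\min\left(R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}\right),
\end{equation*}
where the minimum is taken over orthonormal four-frames. The condition $\psi\geq0$ is preserved by the flow \cite{Ham97,BS09,Ng10}. Writing $S$ for the scalar curvature, a solution is called \emph{uniformly PIC} if $\psi\geq\theta S>0$ for a constant $\theta>0$.

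Li, Ni and Wang \cite{LNW} proved that a four-dimensional shrinking soliton with $\psi>0$ is a quotient of $\Sp^4$ or $\Sp^3\times\R$. The subsequent classification results for ancient solutions in higher dimensions assume uniform positivity. Brendle--Naff \cite{BN} and Brendle--Daskalopoulos--Naff--\v{S}e\v{s}um \cite{BDNS} classified the noncollapsed, uniformly PIC ancient solutions with bounded nonnegative complex sectional curvature. Cho and Li \cite{CL} showed that the sign of the complex sectional curvature is automatic when $n=4$ or $n\geq12$, using the pinching cones of Brendle \cite{Br19}; see also \cite{Naff}. After work of Chen \cite{Chen} and Cho \cite{Cho}, Brendle and Tsiamis \cite{BT} constructed such cones for all $n\geq5$. These arguments need the constant $\theta$ to get started. It cannot simply be dropped, because Lai's steady solitons \cite{Lai} are noncollapsed and have positive curvature operator, but are not rotationally symmetric.

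Our purpose is to show that uniform positivity follows from a sharp condition on a single number. Normalize a shrinking soliton $X$ by $S+|\nabla f|^2=f$. Its Gaussian density \cite{CHI} is
\begin{equation*}
  \Theta(X)=(4\pi)^{-n/2}\int_X e^{-f}.
\end{equation*}
We write $\Theta_k=\Theta(\Sp^k)=\Theta(\Sp^k\times\R^{n-k})$. These numbers increase with $k$, from $\Theta_2=2/e$ to the limit $\sqrt{2/e}$. The \emph{asymptotic density} $\Theta(g)\in[0,1]$ of an ancient solution is defined in Section 2 through the Nash entropy. When positive, it is the density of any tangent flow at infinity.

\begin{theorem}\label{Main Thm}
Let $(M^n,g(t))$, $n\geq4$, be a nonflat ancient solution with nonnegative isotropic curvature and $\Theta(g)>\Theta_{n-2}$. Then, up to parabolic scaling and translation in time, it is the shrinking round sphere $\Sp^n$, the shrinking round cylinder $\Sp^{n-1}\times\R$, the Bryant soliton, or Perelman's ancient oval.

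Moreover, for each $\Theta>\Theta_{n-2}$ there is $\delta=\delta(n,\Theta)>0$ such that the conclusion holds for all nonflat ancient solutions with $\Theta(g)\geq\Theta$ and $\psi\geq-\delta S$.
\end{theorem}

The example $\Sp^{n-2}\times\R^2$ shows that the threshold cannot be lowered. No sign is assumed for the sectional or Ricci curvature. Since $\Theta_{n-1}>\Theta_{n-2}$, we obtain the following.

\begin{corollary}\label{neck}
There is $\delta=\delta(n)>0$ such that an ancient solution with $\psi\geq-\delta S$, which has $\Sp^{n-1}\times\R$ as a tangent flow at infinity, is the round cylinder, the Bryant soliton, or Perelman's ancient oval.
\end{corollary}

The models for these statements are the theorems of Choi, Haslhofer, Hershkovits and White \cite{CHH,CHHW} on low-entropy and asymptotically cylindrical mean curvature flows, which need no curvature assumption. Theorem \ref{Main Thm} rests on a pinching estimate which holds for flows of finite duration and uses the pointed Nash entropy $\N$ at one point only.

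\begin{theorem}\label{pinching}
For $n\geq4$ and $\Theta>\Theta_{n-2}$ there are positive constants $\delta,\theta,C$ with the following property. Let $g(t)$, $t\in[t_0-r_0^2,t_0]$, be a Ricci flow on $M^n$ with
\begin{equation*}
  \psi\geq-\delta\left(|S|+r_0^{-2}\right).
\end{equation*}
If $\N_{x,t_0}(r_0^2)\geq\log\Theta$ and $|\Rm|(x,t_0)>Cr_0^{-2}$, then $\psi(x,t_0)\geq\theta|\Rm|(x,t_0)$.
\end{theorem}

An application to closed manifolds whose initial isotropic curvature is slightly negative is given in Corollary \ref{closed}.

We do not settle the more general question of whether, for $n\geq5$, every ancient solution with $\psi\geq0$ has nonnegative complex sectional curvature. Theorem \ref{Main Thm} answers it above the density $\Theta_{n-2}$. It says nothing at or below that density, and in particular nothing about necks with nontrivial fundamental group.

\section{Preliminaries}
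This section records the known results that we use, and then outlines the proof.

Let $K$ be the heat kernel of a Ricci flow. For $\tau>0$ write
\begin{equation*}
  d\nu_{x,t;t-\tau}=K(x,t;\cdot,t-\tau)\,dV_{t-\tau}=(4\pi\tau)^{-n/2}e^{-h}\,dV_{t-\tau}.
\end{equation*}
This is a probability measure, and the pointed Nash entropy is
\begin{equation*}
  \N_{x,t}(\tau)=\int_M h\,d\nu_{x,t;t-\tau}-\frac n2.
\end{equation*}
Bamler's theory \cite{B1,B2,B3} is written for closed manifolds, and it extends to our class of flows by the appendix of \cite{B4}. The first lemma is taken from \cite[Sections 5, 6 and 10]{B1}. Part (b) goes back to Hein and Naber \cite{HN}.

\begin{lemma}\label{nash}
{\rm(a)} $\N_{x,t}(\tau)$ is continuous and nonincreasing in $\tau$, and tends to $0$ as $\tau\to0$.

{\rm(b)} There is $\e=\e(n)>0$ such that $\N_{x,t}(r^2)\geq-\e$ implies $|\Rm|(x,t)\leq(\e r)^{-2}$.

{\rm(c)} An ancient solution whose Nash entropy is uniformly bounded below is $\kappa$-noncollapsed on all scales for some $\kappa>0$.
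\end{lemma}

On an ancient solution, the limit of $\N_{x,t}(\tau)$ as $\tau\to\infty$ does not depend on $(x,t)$; see \cite[Corollary 5.11]{B1} and \cite{MZ}. We denote it by $\log\Theta(g)$.

The next lemma summarizes what we need from the compactness theory of \cite{B2} and the structure theorems in \cite[Section 2]{B3}.

\begin{lemma}\label{limits}
Let $(M_i^n,g_i(t))$, $t\in[-T_i,0]$, be Ricci flows with $T_i\to\infty$. Let $x_i\in M_i$, and suppose that $\N_{x_i,0}(\tau)\to W\in\R$ for every $\tau>0$. Then a subsequence $\mathbb F$-converges to a metric soliton. Its time $-1$ slice $X$ has the following properties.

{\rm(a)} $X$ is the metric completion of a connected Riemannian $n$-manifold $(\mathcal R,g)$, and the singular set $X\setminus\mathcal R$ has codimension at least four. On $\mathcal R$ there is a solution $f$ of \eqref{eq:soliton} with $S+|\nabla f|^2=f$ and $(4\pi)^{-n/2}\int_{\mathcal R}e^{-f}=e^W$.

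{\rm(b)} On compact subsets of $\mathcal R$, after pulling back by embeddings, $g_i(-1)$ converges smoothly to $g$, and $K(x_i,0;\cdot,-1)$ converges smoothly to $(4\pi)^{-n/2}e^{-f-W}$.

{\rm(c)} Every tangent cone of $X$, and every iterated tangent cone, is a metric cone with Ricci-flat regular part. It arises as in {\rm(a)} and {\rm(b)} from parabolic blow-ups of the flows $g_i$, and its volume ratio relative to $\R^n$ is at least $e^W$. A point at which $\R^n$ is a tangent cone is regular.
\end{lemma}

Regarding the volume bound in (c), the logarithm of the volume ratio of a tangent cone is the limit as $\tau\to0$ of the Nash entropy based at the point in question. By monotonicity it is at least the limit as $\tau\to\infty$, which equals $W$ by \cite[Corollary 5.11]{B1}.

If $\Theta(g)>0$, the lemma applies to the blow-downs $\tau_i^{-1}g(\tau_it)$, $\tau_i\to\infty$, with $W=\log\Theta(g)$. The limits are the tangent flows at infinity. Bamler \cite{B4} also proved the following.

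\begin{lemma}\label{pi1}
If $\Theta(g)>0$, then $\pi_1(M)$ is a quotient of the fundamental group of the regular part of any tangent flow at infinity.
\end{lemma}

We turn to the curvature. For an algebraic curvature tensor $R$ and an orthonormal four-frame $F$, put
\begin{equation*}
  I(R;F)=R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}.
\end{equation*}
The average of $I(R;F)$ over any $\mathrm{SO}(n)$-orbit of frames is $\frac{4S}{n(n-1)}$. In a moving orthonormal frame the curvature evolves by $(\partial_t-\Delta)R=Q(R)$, where
\begin{equation*}
  Q(R)_{ijkl}=\sum_{p,q}\left(R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}\right).
\end{equation*}

\begin{lemma}\label{algebra}
Suppose that $R$ has nonnegative isotropic curvature.

{\rm(a)} If $I(R;F)=0$, then $I(Q(R);F)\geq0$.

{\rm(b)} The trace of $\Ric(R)$ on any four-plane is nonnegative.

{\rm(c)} If $\Ric(R)=0$, then $R=0$.
\end{lemma}

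Part (a) is due to Brendle--Schoen \cite{BS09} and Nguyen \cite{Ng10}. Part (b) is contained in \cite[Lemma 2.1]{BT} for $n\geq5$, and says $S\geq0$ for $n=4$. For part (c) see \cite{MW93}.

The following classification results for solitons require no curvature bound. Part (a) is due to Li and Ni \cite{LN}, and part (b) is \cite[Corollary 1.2(ii)]{BT}, which for $n=4$ comes from \cite{LNW}.

\begin{lemma}\label{solitons}
Let $X$ be a complete gradient shrinking soliton.

{\rm(a)} If $X$ is weakly PIC1, or is K\"ahler with nonnegative orthogonal bisectional curvature, then $X$ is locally symmetric.

{\rm(b)} If $X$ is uniformly PIC, then it is a quotient of $\Sp^n$ or $\Sp^{n-1}\times\R$.
\end{lemma}

Finally we state the classification of uniformly PIC ancient solutions in the form that we need.

\begin{lemma}\label{uniform}
Let $(M^n,g(t))$ be a simply connected, $\kappa$-noncollapsed ancient solution with $\psi\geq\theta|\Rm|>0$ for some $\theta>0$. Then it is one of the four solutions in Theorem \ref{Main Thm}.
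\end{lemma}

For noncompact $M$ this is \cite[Corollary 1.2(i)]{BT}, which builds on \cite{BN,CL}. If $M$ is compact, it is diffeomorphic to $\Sp^n$ by \cite[Theorem 1.1]{BT}, and it has nonnegative complex sectional curvature. The latter is proved in \cite[Section 4]{CL} for $n=4$. For $n\geq5$ the solution is weakly PIC1 by \cite[Proposition 3.1 and Theorem 3.3]{CL} applied to the cones of \cite[Theorem 1.3]{BT}, and one then uses \cite[Proposition 6.2]{LN}. The Harnack inequality \cite{Br09} bounds the curvature on $(-\infty,0]$, and \cite{BDNS} applies.

We now explain the strategy. The ratio $\psi/S$ does not satisfy a maximum principle, but $\psi$ itself is a supersolution of the heat equation wherever it is nonnegative. So $\psi(x,t)$ is bounded below by its averages against the conjugate heat kernel at earlier times. By Lemma \ref{nash}(b), $|\Rm|(x,t)$ is bounded above in terms of the scale at which the Nash entropy first drops by $\e$. The total drop is bounded, so the flow is almost self-similar at some comparable scale. This way of selecting a scale is that of quantitative stratification \cite{CN,B3}. If $\psi(x,t)$ were much smaller than $|\Rm|(x,t)$, we would obtain in the limit a nonflat, possibly singular, shrinking soliton with $\psi\equiv0$. We show that such a soliton is smooth when its density exceeds $1/2$, that it is then locally symmetric, and that its density is at most $\Theta_{n-2}$.

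\section{Proof of Theorem \ref{Main Thm}}
We write $\psi_-=\max\{-\psi,0\}$. Differential inequalities for $\psi$ are meant in the barrier sense: at each point there is a smooth function which touches $\psi$ from above and satisfies the inequality there. The first computation is a variant of the one used by Brendle \cite{Br10} for Einstein metrics.

\begin{proposition}\label{super}
Along any Ricci flow,
\begin{equation}\label{eq:psi}
  \left(\frac{\partial}{\partial t}-\Delta\right)\psi\geq-2\psi_-|\Ric|-\frac{n-1}{2}\psi_-^2.
\end{equation}
Consequently there is $\Lambda=\Lambda(n)\geq1$ with the following property. Suppose that $S\geq-1$ and $\psi\geq-\delta(|S|+1)$ on $M\times[-\tau,0]$, where $0<\delta\leq1$. Then the function $u=\psi+\Lambda\delta(S+2t)$ satisfies
\begin{equation}\label{eq:u}
  u\geq-3\Lambda\delta(1+\tau),\qquad u(x,0)\geq\int_M u\,d\nu_{x,0;-\tau}.
\end{equation}
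\end{proposition}

\begin{proof}
Fix a point in space-time and a frame $F$ which realizes $\psi$ there. Extend $F$ by radial parallel transport in space and by Uhlenbeck's trick in time. Then $I(R;F)$ touches $\psi$ from above, and $(\partial_t-\Delta)I(R;F)=I(Q(R);F)$ at the given point.

Let $E=\frac12\id\wedge\id$ be the curvature tensor of the unit sphere, where $\wedge$ is the Kulkarni--Nomizu product. The tensor $R_0=R-\frac\psi4E$ has nonnegative isotropic curvature, and $I(R_0;F)=0$. We have
\begin{equation*}
  Q(R)=Q(R_0)+\frac{\psi}{2}\Ric(R_0)\wedge\id+\frac{n-1}{8}\psi^2E.
\end{equation*}
By Lemma \ref{algebra}(a),
\begin{equation*}
  I(Q(R);F)\geq\psi\sum_{i=1}^4\Ric(R_0)_{ii}+\frac{n-1}{2}\psi^2=\psi\sum_{i=1}^4\Ric_{ii}-\frac{n-1}{2}\psi^2.
\end{equation*}
If $\psi\geq0$, the middle expression is nonnegative by Lemma \ref{algebra}(b). If $\psi<0$, we use the last expression and $\sum_1^4\Ric_{ii}\leq2|\Ric|$. This gives \eqref{eq:psi}.

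Under the additional assumptions, $\psi_-\leq\delta(\sqrt n|\Ric|+1)$. Thus the right side of \eqref{eq:psi} is at least $-2\Lambda\delta(|\Ric|^2+1)$ for a suitable $\Lambda=\Lambda(n)\geq1$. Since $(\partial_t-\Delta)S=2|\Ric|^2$, it follows that $(\partial_t-\Delta)u\geq0$. The function $u$ is bounded. So, by the maximum principle, it dominates the bounded solution of the heat equation with the same values at time $-\tau$. This is the second inequality in \eqref{eq:u}. For the first, note that $|S|\leq S+2$, so that
\begin{equation*}
  u\geq(\Lambda-1)\delta S-3\delta-2\Lambda\delta\tau\geq-3\Lambda\delta(1+\tau).\qedhere
\end{equation*}
\end{proof}

\begin{proposition}\label{smooth}
In the setting of Lemma \ref{limits}, suppose that $e^W>\frac12$, and that the flows $g_i$ satisfy $\psi\geq-\eta_i(|S|+1)$ with $\eta_i\to0$. Then $X$ is a smooth complete gradient shrinking soliton with $\psi\geq0$ and $\Theta(X)=e^W$.
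\end{proposition}

\begin{proof}
By Lemma \ref{limits}(a) and (b), it suffices to show that $X$ has no singular point. Suppose it has one. Then the family $\mathcal C$ of iterated tangent cones of $X$ other than $\R^n$ is nonempty.

The inequality $\psi\geq-\eta_i(|S|+1)$ persists under parabolic blow-up. By Lemma \ref{limits}(c), the regular part of each cone in $\mathcal C$ therefore has $\psi\geq0$ and $\Ric=0$. It is flat by Lemma \ref{algebra}(c).

Choose a cone $\R^k\times Z$ in $\mathcal C$ with $k$ maximal. If $Z$ had a singular point other than its vertex, a tangent cone at that point would belong to $\mathcal C$ and would split off $\R^{k+1}$. Hence $Z$ is the cone over a closed manifold of constant curvature one. This manifold is connected, because the regular part is connected. It has dimension at least three, because the singular set has codimension at least four. Thus $Z=\R^{n-k}/\Gamma$ for a nontrivial finite group $\Gamma$. The volume ratio of $\R^k\times Z$ is then $1/|\Gamma|\leq\frac12<e^W$, contradicting Lemma \ref{limits}(c).
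\end{proof}

The holonomy argument in the next proof follows the treatment of compact manifolds in \cite{BS08,Ses}.

\begin{proposition}\label{symmetric}
Let $X^n$ be a nonflat complete gradient shrinking soliton with $\psi\equiv0$. Then its universal cover is $N^k\times\R^{n-k}$, where $N$ is a simply connected compact symmetric space with $\Ric=\frac12g$. If $k\geq n-1$, then $N$ is not a round sphere.
\end{proposition}

\begin{proof}
We may assume that $X$ is simply connected. We first note that a shrinking soliton with $S\equiv0$ is Ricci-flat, because $\Delta S-\langle\nabla f,\nabla S\rangle=S-2|\Ric|^2$. Also, a complete manifold with $\nabla\nabla f=cg$ for a constant $c\neq0$ is flat. Hence a nonflat shrinking soliton cannot have $S\equiv0$, and if it is Einstein, then $\Ric=\frac12g$ and it is compact.

By \eqref{eq:soliton}, the function $f$ splits along the de Rham decomposition, so each factor is a shrinking soliton. It suffices to show that each nonflat irreducible factor $Y$ is symmetric. If $\dim Y\leq3$, this follows from the classification of shrinking solitons in low dimensions; see \cite{CCZ}. Assume $\dim Y\geq4$.

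Suppose first that $Y\neq X$. Let $e_1,\dots,e_4$ be orthonormal vectors tangent to $Y$, let $e$ be a unit vector orthogonal to $Y$, and let $\lambda\in[0,1]$. The frame $\{e_1,e_2,e_3,\lambda e_4+\sqrt{1-\lambda^2}\,e\}$ gives
\begin{equation*}
  R_{1313}+\lambda^2R_{1414}+R_{2323}+\lambda^2R_{2424}-2\lambda R_{1234}\geq0.
\end{equation*}
So $Y$ is weakly PIC1, and Lemma \ref{solitons}(a) applies.

Suppose now that $Y=X$ and that $X$ is not symmetric. Since $X$ is not Ricci-flat, Berger's theorem leaves the holonomy groups $\mathrm{SO}(n)$, $\mathrm U(n/2)$ and $\mathrm{Sp}(n/4)\cdot\mathrm{Sp}(1)$, the last with $n\geq8$.

By the strong maximum principle of Brendle and Schoen \cite{BS08}, the set of frames with $I(R;F)=0$ is invariant under parallel transport. Its proof is an application of Bony's maximum principle on the frame bundle and is local, so it applies to the Ricci flow generated by $X$. If the holonomy is $\mathrm{SO}(n)$, then at each point $I(R;\cdot)$ vanishes on a whole $\mathrm{SO}(n)$-orbit of frames. Averaging gives $S\equiv0$, which is impossible.

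If the holonomy is $\mathrm U(n/2)$, then $X$ is a K\"ahler soliton. Its orthogonal bisectional curvature is nonnegative because $\psi\geq0$; see \cite{Ses}. So $X$ is symmetric by Lemma \ref{solitons}(a). In the remaining case $X$ is Einstein, hence compact, and it is symmetric by Brendle's theorem \cite{Br10}. Both conclusions contradict our assumption.

The last assertion holds because $\Sp^n$ and $\Sp^{n-1}\times\R$ have $\psi>0$.
\end{proof}

\begin{proposition}\label{density}
A nonflat complete gradient shrinking soliton $X^n$ with $\psi\equiv0$ satisfies $\Theta(X)\leq\Theta_{n-2}$.
\end{proposition}

\begin{proof}
Passing to the universal cover does not decrease the density. By Proposition \ref{symmetric} it therefore suffices to bound $\Theta(N^k\times\R^{n-k})=\Theta(N)$. The density of a compact Einstein $k$-manifold, scaled so that $\Ric=\lambda g$, is
\begin{equation}\label{eq:einstein}
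  \Theta(N)=\left(\frac{\lambda}{2\pi e}\right)^{k/2}\Vol(N).
\end{equation}
Write Stirling's formula as $\Gamma(m+1)=\sqrt{2\pi}\,m^{m+1/2}e^{-m+s(m)}$, where $s$ is decreasing and $0<s(m)<\frac1{12m}$. Then \eqref{eq:einstein} gives
\begin{equation*}
  \Theta_j=\sqrt{2/e}\;e^{-s\left(\frac{j-1}{2}\right)}.
\end{equation*}
Thus $\Theta_j$ is increasing, and
\begin{equation}\label{eq:ratio}
  \Theta_{j+1}\leq e^{1/24}\,\Theta_j\qquad\text{for }j\geq3.
\end{equation}
For $j\geq5$ this follows from $s(2)<\frac1{24}$. For $j=3,4$ it follows from the values $\Theta_3=0.790\ldots$, $\Theta_4=0.812\ldots$ and $\Theta_5=0.823\ldots$.

If $k\leq n-2$, Bishop's inequality gives $\Theta(N)\leq\Theta_k\leq\Theta_{n-2}$. From now on let $k\geq n-1$. Then $N$ is not a sphere, so $k\geq4$.

Suppose that $N$ has rank one. With sectional curvatures in $[1,4]$, the pairs $(\lambda,\Vol)$ for $\mathbb CP^m$, $\mathbb HP^m$ and $\mathbb OP^2$ are respectively
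\begin{equation*}
  \left(2m+2,\ \frac{\pi^m}{m!}\right),\qquad\left(4m+8,\ \frac{\pi^{2m}}{(2m+1)!}\right),\qquad\left(36,\ \frac{6\pi^8}{11!}\right).
\end{equation*}
By \eqref{eq:einstein} and Stirling's formula,
\begin{equation*}
  \Theta(\mathbb CP^m)\leq\frac{(1+1/m)^m}{\sqrt{2\pi m}},\qquad
  \Theta(\mathbb HP^m)\leq\frac{(1+2/m)^{2m}}{(2m+1)\sqrt{4\pi m}},\qquad
  \Theta(\mathbb OP^2)<0.56.
\end{equation*}
For $m\geq2$ the first two bounds are less than $0.64$. One checks this directly for $m\leq4$, and for $m\geq5$ one bounds the numerators by $e$ and $e^4$. Hence $\Theta(N)<2/e\leq\Theta_{n-2}$.

Suppose that $N$ has rank at least two. If $k=4$, then $N=\Sp^2\times\Sp^2$ and $\Theta(N)=4/e^2<2/e$. If $k\geq5$, scale so that $\lambda=k-2$. Each unit vector $v$ is tangent to a two-dimensional flat. So the Jacobi operator on $v^\perp$ has the eigenvalue $0$, together with $k-2$ further eigenvalues $\kappa_i\geq0$ of mean one. The first conjugate point in the direction $v$ occurs at distance at most $\pi$. Before that point, the volume element in polar coordinates is
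\begin{equation*}
  r\prod_{i=1}^{k-2}\frac{\sin(\sqrt{\kappa_i}\,r)}{\sqrt{\kappa_i}}\leq r\sin^{k-2}r.
\end{equation*}
Here we used Jensen's inequality and the concavity of $\kappa\mapsto\log\big(\sin(\sqrt\kappa\,r)/\sqrt\kappa\big)$ on $[0,\pi^2/r^2)$, which follows from the product formula for the sine. Since $\cos\rho\leq e^{-\rho^2/2}$ for $|\rho|\leq\pi/2$,
\begin{equation*}
  \frac{\Vol(N)}{\Vol(\Sp^{k-1})}\leq\int_0^\pi r\sin^{k-2}r\,dr=\frac\pi2\int_0^\pi\sin^{k-2}r\,dr\leq\frac\pi2\sqrt{\frac{2\pi}{k-2}}.
\end{equation*}
The unit sphere $\Sp^{k-1}$ also has $\lambda=k-2$. So \eqref{eq:einstein} and \eqref{eq:ratio} yield
\begin{equation*}
  \Theta(N)\leq\frac{\pi}{2\sqrt e}\,\Theta_{k-1}\leq\frac{\pi e^{1/24}}{2\sqrt e}\,\Theta_{k-2}.
\end{equation*}
The last coefficient is $0.993\ldots$, and $\Theta_{k-2}\leq\Theta_{n-2}$. This completes the proof.
\end{proof}

We can now bound $\psi$ from below at the scale where the entropy first drops. Let $\e$ be the constant of Lemma \ref{nash}(b).

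\begin{proposition}\label{one scale}
For each $\Theta>\Theta_{n-2}$ there is $\delta\in(0,1)$ with the following property. Let $g(t)$, $t\in[-\delta^{-1},0]$, be a Ricci flow on $M^n$ with $S\geq-1$ and $\psi\geq-\delta(|S|+1)$. If a point $x\in M$ satisfies
\begin{equation*}
  \N_{x,0}(1)=-\e,\qquad\N_{x,0}(\delta^{-1})\geq\log\Theta,
\end{equation*}
then $\psi(x,0)\geq\delta$.
\end{proposition}

\begin{proof}
Otherwise there are $\delta_i\to0$ and pointed flows $(M_i,g_i(t),x_i)$ which satisfy the hypotheses with $\delta=\delta_i$, but have $\psi(x_i,0)<\delta_i$. Let $u_i$ be the function of Proposition \ref{super}. Lemma \ref{nash}(b) bounds the curvature at $(x_i,0)$, so
\begin{equation}\label{eq:small}
  u_i(x_i,0)\leq C_n\delta_i.
\end{equation}

Let $m_i$ be the largest integer with $e^{2m_i^2}\leq\delta_i^{-1/3}$. Then $m_i\to\infty$. On the interval $[1,e^{2m_i^2}]$ the function $\N_{x_i,0}$ is monotone, with values in $[\log\Theta,-\e]$. Divide this interval into $m_i$ intervals whose endpoints have ratio $e^{2m_i}$. On one of them, say $[e^{-m_i}\tau_i,e^{m_i}\tau_i]$, the entropy varies by at most $|\log\Theta|/m_i$. Note that $1\leq\tau_i\leq\delta_i^{-1/3}$.

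Consider the flows $\tilde g_i(t)=\tau_i^{-1}g_i(\tau_it)$. They are defined on intervals of length $(\delta_i\tau_i)^{-1}\to\infty$. After passing to a subsequence, their Nash entropies based at $(x_i,0)$ converge at every scale to the same number $W\in[\log\Theta,-\e]$. They also satisfy $\psi\geq-\delta_i\tau_i(|S|+1)$, with $\delta_i\tau_i\to0$. Since $\Theta>\Theta_{n-2}\geq2/e>\frac12$, Proposition \ref{smooth} shows that the limit $X$ is a smooth complete shrinking soliton with $\psi\geq0$ and $\Theta(X)=e^W$. A complete flat shrinking soliton is the Gaussian soliton, which has density one. As $W<0$, $X$ is not flat.

We claim that $\psi\equiv0$ on $X$. In terms of the metric $\tilde g_i(-1)$, put
\begin{equation*}
  \tilde u_i=\tau_i\,u_i(\cdot,-\tau_i)=\psi+\Lambda\delta_iS-2\Lambda\delta_i\tau_i^2,
\end{equation*}
and let $\tilde\nu_i$ be the conjugate heat kernel measure of $\tilde g_i$ at time $-1$, based at $(x_i,0)$. By \eqref{eq:u} and \eqref{eq:small},
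\begin{equation*}
  \tilde u_i\geq-6\Lambda\delta_i\tau_i^2,\qquad\int_{M_i}\tilde u_i\,d\tilde\nu_i\leq C_n\delta_i\tau_i.
\end{equation*}
Both bounds tend to zero, since $\delta_i\tau_i^2\leq\delta_i^{1/3}$. As $\tilde\nu_i$ is a probability measure, it follows that $\int_{M_i}|\tilde u_i|\,d\tilde\nu_i\to0$. By Lemma \ref{limits}(b), on compact subsets of $X$ the functions $\tilde u_i$ converge to $\psi$, and the measures $\tilde\nu_i$ converge to a measure with positive density. This proves the claim.

Proposition \ref{density} now gives $\Theta\leq e^W\leq\Theta_{n-2}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pinching}]
Take $\delta$ from Proposition \ref{one scale}, and set $\theta=\delta\e^2$ and $C=n/(\delta\e^2)$. Since $|\Rm|(x,t_0)>Cr_0^{-2}$, Lemma \ref{nash}(b) shows that $\N_{x,t_0}(\delta r_0^2/n)<-\e$. By Lemma \ref{nash}(a), there is $r>0$ with $r^2\leq\delta r_0^2/n$ and $\N_{x,t_0}(r^2)=-\e$.

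Translate and rescale so that $t_0=0$ and $r=1$. Then $r_0^2\geq n/\delta$. On $[-\delta^{-1},0]$ we have $\psi\geq-\delta(|S|+1)$, and the maximum principle gives
\begin{equation*}
  S\geq-\frac{n}{2(t+r_0^2)}\geq-\frac{n\delta}{2(n-1)}\geq-1.
\end{equation*}
Moreover $\N_{x,0}(\delta^{-1})\geq\N_{x,0}(r_0^2)\geq\log\Theta$. Proposition \ref{one scale} gives $\psi(x,0)\geq\delta$, while Lemma \ref{nash}(b) gives $|\Rm|(x,0)\leq\e^{-2}$. Hence $\psi(x,0)\geq\theta|\Rm|(x,0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main Thm}]
The first assertion follows from the second with $\Theta=\Theta(g)$. So let $\delta$ and $\theta$ be as in Theorem \ref{pinching}, and assume $\Theta(g)\geq\Theta$ and $\psi\geq-\delta S$. Since $\N_{x,t}(\tau)\geq\log\Theta$ for all $x$, $t$ and $\tau$, we can apply Theorem \ref{pinching} at any point with $r_0$ arbitrarily large. We obtain
\begin{equation}\label{eq:uniform}
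  \psi\geq\theta|\Rm|\qquad\text{on }M\times(-\infty,0].
\end{equation}
In particular $|\Rm|\leq\theta^{-1}\frac{4S}{n(n-1)}$. If $S$ vanished at some point, the strong maximum principle would make the solution flat at all earlier times. It would then stay flat, since its curvature is bounded on compact time intervals. Thus $S>0$, and $|\Rm|>0$ everywhere. By Lemma \ref{nash}(c), the solution is $\kappa$-noncollapsed.

It remains to show that $M$ is simply connected. Let $X$ be a tangent flow at infinity. By Proposition \ref{smooth}, it is a smooth complete shrinking soliton with $\Theta(X)=\Theta(g)$, and it inherits \eqref{eq:uniform}. It is not flat, because $\Theta(g)<1$ by Lemma \ref{nash}(b). So it has $S>0$ by the strong maximum principle, and it is uniformly PIC. By Lemma \ref{solitons}(b), $X$ is a quotient of $\Sp^n$ or $\Sp^{n-1}\times\R$. A nontrivial quotient has density at most $\Theta_n/2<\frac12$, so $X$ is simply connected. Lemma \ref{pi1} shows that $M$ is simply connected, and Lemma \ref{uniform} completes the proof.
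\end{proof}

Corollary \ref{neck} follows by taking $\Theta=\Theta_{n-1}$.

Above the density threshold, the pinching estimate also maintains its own hypothesis along the flow. This gives the following consequence for closed manifolds, in which $\mu$ denotes Perelman's entropy \cite{Per}.

\begin{corollary}\label{closed}
Given $n\geq4$, $\Theta>\Theta_{n-2}$ and $T>0$, there are positive constants $\delta',\theta,C'$ with the following property. Let $(M^n,g_0)$ be a closed manifold with
\begin{equation*}
  |\Rm|\leq1,\qquad\psi\geq-\delta',\qquad\mu(g_0,\tau)\geq\log\Theta\ \text{ for }0<\tau\leq T.
\end{equation*}
Then the Ricci flow starting at $g_0$ satisfies $\psi\geq\theta|\Rm|-C'$ at all times $t\leq T$ at which it exists.
\end{corollary}

\begin{proof}
Let $\delta,\theta,C$ be as in Theorem \ref{pinching}. Choose $r_0=r_0(n)$ so that $|\Rm|\leq2$ for $t\leq r_0^2$, and put $C_1=\max\{2,Cr_0^{-2}\}$. For $r_0^2\leq t\leq T$, Perelman's monotonicity gives
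\begin{equation*}
  \N_{x,t}(r_0^2)\geq\mu\big(g(t-r_0^2),r_0^2\big)\geq\mu(g_0,t)\geq\log\Theta.
\end{equation*}
As long as $\psi\geq-\delta r_0^{-2}$ has held on $M$ up to time $t\leq T$, Theorem \ref{pinching} shows that $\psi\geq\theta|\Rm|$ wherever $|\Rm|>C_1$. Hence $|\Rm|\leq C_1$ wherever $\psi<0$. By \eqref{eq:psi}, we get $(\partial_t-\Delta)\psi\geq-C_2\psi_-$ with $C_2=C_2(n,\Theta)$, and therefore $\psi\geq-\delta'e^{C_2t}$.

Choose $\delta'$ so that $\delta'e^{C_2T}<\delta r_0^{-2}$. Then the inequality $\psi\geq-\delta r_0^{-2}$ cannot fail for a first time in $[0,T]$. The assertion follows with $C'=\theta C_1+\delta r_0^{-2}$.
\end{proof}

\end{document}
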